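\documentclass[12pt]{amsart}
\usepackage{amssymb,amsthm,a4wide}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\area}{\operatorname{area}}
\newcommand{\Av}{\operatorname{Av}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\Nil}{\operatorname{Nil}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\Rm}{\operatorname{Rm}}
\newcommand{\SLt}{\widetilde{\operatorname{SL}_2(\R)}}
\newcommand{\Sol}{\operatorname{Sol}}
\newcommand{\vol}{\operatorname{vol}}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}

\begin{document}

\title[Diameter Growth]{Diameter Growth and the Long-Time Behavior of Ricci Flow}
\author{Claude}
\date{Autonomous unpublished manuscript}

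\begin{abstract}
Let $g(t)$ be an immortal Ricci flow on a closed orientable three-manifold. If $\liminf \diam(g(t))/(\sqrt t\log\log t)<2\sqrt2$ then $g(t)/t$ has a compact Gromov-Hausdorff limit and the lifted flow on the universal cover approaches a homogeneous expanding soliton. The constant $2\sqrt2$ is sharp. With no diameter hypothesis both conclusions can fail, even on the product of a surface and a circle.
\end{abstract}

\maketitle

\section{Introduction}\label{s1}

By the work of Perelman and Bamler \cite{B}, a suitably performed Ricci flow with surgery on a closed three-manifold eventually becomes empty or smooth, and its curvature is then $O(t^{-1})$. What remains is to understand whether the smooth flow finds Thurston's geometries.

Throughout, $M$ is a closed connected orientable three-manifold. A Ricci flow $g(\cdot)$ on $M$ is \emph{immortal} if it is defined on $[1,\infty)$. Put $\widehat g(t)=g(t)/t$ and $g_s(t)=g(st)/s$, and let $\widetilde g_s$ be the lift of $g_s$ to the universal cover $\widetilde M$.

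Lott \cite[Theorem 1.2]{L10} proved that if $\diam(M,g(t))=O(\sqrt t)$ then $M$ has a single Thurston type and $\widetilde g_s$ approaches a homogeneous expanding soliton. For type $H^2\times\R$ he obtained Gromov-Hausdorff convergence of $\widehat g(t)$ along subsequences. For type $\SLt$ both limits were obtained along one sequence only. The diameter bound is automatic for type $H^3$ by Perelman's work, and Lott recently showed that it is automatic for types $\R^3$, $\Nil$ and $\Sol$ \cite{L26}. Whether this holds for all Thurston types is Question 1.7 of \cite{B}. An affirmative answer is suggested in \cite[Remark 1.4]{L10} and \cite[Section 1.4]{L26}.

We show that the answer is negative, and we find the optimal diameter hypothesis.

\begin{theorem}\label{A}
Let $(M,g(\cdot))$ be an immortal Ricci flow such that
\begin{equation}\label{hyp}
\liminf_{t\to\infty}\ \frac{\diam(M,g(t))}{\sqrt t\,\log\log t}\ <\ 2\sqrt2 .
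\end{equation}
Then $\diam(M,g(t))=O(\sqrt t)$ and $M$ has a single Thurston type. The Gromov-Hausdorff limit $X=\lim_{t\to\infty}(M,\widehat g(t))$ exists. For each $\widetilde m\in\widetilde M$, so does the smooth pointed limit $\lim_{s\to\infty}(\widetilde M,\widetilde m,\widetilde g_s(\cdot))$. They are as follows.
\[
\begin{array}{lll}
\text{Type}&X&\text{Limit of }\widetilde g_s(t)\\ \hline
\R^3&\text{point}&g_{flat}\\
\Nil&\text{point}&\frac{1}{3t^{1/3}}(dx+\frac y2dz-\frac z2dy)^2+t^{1/3}(dy^2+dz^2)\\
\Sol&\text{circle or interval}&e^{-2z}dx^2+e^{2z}dy^2+4t\,dz^2\\
H^3&(M,4g_{hyp})&4t\,g_{hyp}\\
H^2\times\R,\ \SLt&\text{closed $2$-orbifold}&2t\,g_{hyp}+g_\R
\end{array}
\]
In the last line, $X$ has constant curvature $-\frac12$, and its Gromov-Hausdorff distance from $(M,\widehat g(t))$ is $O(t^{-c})$ for some $c>0$.
\end{theorem}

The first four lines of the table are quoted from \cite{B,L26}. What we prove is that under (\ref{hyp}), every other flow is described by the last line. The full convergence asserted there is new even when the diameter is $O(\sqrt t)$.

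\begin{theorem}\label{Bthm}
Let $M$ be any oriented circle bundle over a closed oriented surface of genus at least two, so that $M$ has type $H^2\times\R$ or $\SLt$.\\
1. There is an immortal Ricci flow on $M$ with
\[
\lim_{t\to\infty}\frac{\diam(M,g(t))}{\sqrt t\,\log\log t}=2\sqrt2 .
\]
2. There is a nonempty $C^\infty$-open set of metrics on $M$ whose Ricci flows are immortal and satisfy $c\sqrt t\log t\le\diam(M,g(t))\le C\sqrt t\log t$ for large $t$, with $c,C>0$.\\
3. For one of the flows in part 2, there are $\widetilde m\in\widetilde M$ and $s_j\to\infty$ so that $(\widetilde M,\widetilde m,\widetilde g_{s_j}(1))$ converges smoothly to a manifold that is not locally homogeneous.
\end{theorem}

These flows split $M$ along a torus which is not part of its geometric decomposition. Hence Question 1.6 of \cite{B}, on whether the flow produces the minimal decomposition, also has a negative answer. The following statement holds with no diameter hypothesis. It identifies the limits asked about in \cite[Question 1.8]{B}. For warped products, the corresponding result is due to Lott and Sesum \cite[Theorem 1.1(iv)]{LS}.

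\begin{theorem}\label{Cthm}
Let $(M,g(\cdot))$ be any immortal Ricci flow. Suppose that $t_j\to\infty$ and that $(M,x_j,\widehat g(t_j))$ has a two-dimensional pointed Gromov-Hausdorff limit $X$. Then $X$ is a complete finite-area orbifold of constant curvature $-\frac12$, and $(\widetilde M,\widetilde x_j,\widetilde g_{t_j}(\cdot))$ converges to $(H^2\times\R,2t\,g_{hyp}+g_\R)$.
\end{theorem}

\begin{remark}
By part 1 of Theorem \ref{Bthm}, the inequality (\ref{hyp}) has to be strict in order to get the diameter bound and the compact limit $X$. If one asks only for the limit on $\widetilde M$ then the critical growth rate lies between $\sqrt t\log\log t$ and $\sqrt t\log t$. We do not determine it.
\end{remark}

\begin{remark}
Here is the idea behind Theorem \ref{Bthm}. Suppose that the base has a short separating geodesic of length $\ell$, and that the logarithm of the fiber length jumps by $\delta$ across it. Heat passes slowly through the collar, while the gradient of the fiber length stretches the collar. In the time $\tau=\log t$ one expects $\delta'\approx-\ell\delta$ and $\ell'\approx-\delta^2\ell$, up to constants. Either $\ell$ has a positive limit, or it decays exponentially, or one is on the separatrix, where $\ell$ is comparable to $1/\tau$.
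\end{remark}

We use the structure theorem of \cite{B}, the compactness theorem of \cite{L07}, and the reduced equations and ${\mathcal W}_+$-functional of \cite{L10}. The energy identity that drives Sections \ref{s5} and \ref{s6} appears for warped products in \cite{LS}. Section \ref{s4} is a version for circle fibers of the averaging scheme that \cite{L26} uses for torus fibers. Degenerating collars in related flows on surfaces are studied in \cite{BR,RR}.

Section \ref{s2} collects facts about collapsed limits. Section \ref{s3} treats flows with one symmetry and proves Theorem \ref{Cthm}. Section \ref{s4} shows that an approximate circle symmetry improves under the flow. Theorem \ref{A} is proved in Section \ref{s5} and Theorem \ref{Bthm} in Section \ref{s6}. The letters $c,C$ denote positive constants that may change from line to line, and $a\asymp b$ means $ca\le b\le Ca$.

\section{Collapsed Limits}\label{s2}

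In this section we state the results that we take from \cite{B} and from collapsing theory, and we draw two consequences for blowdown limits.

\begin{theorem}[{\cite[Corollaries 1.2, 1.3 and Theorem 1.4]{B}}]\label{bam}
Let $(M,g(\cdot))$ be immortal. Then $M$ is aspherical and $t|\Rm|$ is bounded. If $M$ has type $H^3$ then $\widehat g(t)\to4g_{hyp}$. If $M$ has type $\R^3$, $\Nil$ or $\Sol$ then the pointed Gromov-Hausdorff limits of $\widehat g(t)$ have dimension at most one.

In all other cases there is an $A_0$ with the following property. For each $\mu>0$ there is a $C_\mu$ so that for all large $t$, there are a metric $g'$ which is $\mu$-close to $\widehat g(t)$ in $C^{[1/\mu]}$, and a decomposition of $M$ into pieces of three kinds.\\
1. Disjoint necks of diameter greater than $1/\mu$. A neck is $T^2\times I$, or a twisted interval bundle over the Klein bottle which is double covered by $T^2\times I$. On $T^2\times I$ the metric $g'$ is $T^2$-invariant. The orbits are $\pi_1$-injective in $M$, with diameter less than $\mu$ and second fundamental form bounded by $C_\mu$.\\
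2. Hyperbolic pieces. As $t\to\infty$ they approach truncations of fixed finite-volume hyperbolic manifolds.\\
3. Seifert pieces, of diameter at most $C_\mu$. On them $g'$ is invariant under a local circle action whose orbits have diameter $o(1)$ as $t\to\infty$. Each base orbifold has curvature bounded by $C_\mu$ and area at least $1/C_\mu$. The sum of these areas is at most $A_0$.\\
The pieces in 2 and 3 are the components of the complement of the necks.
\end{theorem}

In the rest of this section, and in the proofs of Theorems \ref{A} and \ref{Cthm}, we may and do assume that $M$ is not of type $H^3$, $\R^3$, $\Nil$ or $\Sol$.

We recall some facts from \cite{CFG}, \cite[Section 5]{L07} and \cite[Sections 3 and 6]{L10}. Given $t_j\to\infty$ and $x_j\in M$, a subsequence of $(M,x_j,g_{t_j}(\cdot))$ converges to a Ricci flow on a complete \'etale groupoid, defined for $t\in(0,\infty)$. We call it a \emph{blowdown limit}. Its orbit space $X$ at time one is the pointed Gromov-Hausdorff limit. It carries a locally constant sheaf of nilpotent Lie algebras of Killing fields, the \emph{local symmetries}. If the sheaf is nonzero then these fields have no common zero. The set of blowdown limits is sequentially compact and is preserved by rescaling and by change of basepoint. A limit of local symmetries is a local symmetry.

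If $\dim X=2$ then the sheaf has rank one, $X$ is an orbifold with cone points, and compact domains in $X$ are bases of Seifert fibrations of domains in $M$. If the orbit through the basepoint has dimension at most one then there is an $r>0$ so that for large $j$,
\begin{equation}\label{cyc}
\pi_1(B_{\widehat g(t_j)}(x_j,r))\ \text{has cyclic image in}\ \pi_1(M),
\end{equation}
since this ball lies in a solid torus or a $3$-ball.

Now fix $\mu$. If the $x_j$ lie in Seifert pieces then $\dim X=2$. By volume comparison, the unit ball about the basepoint of $X$ then has area at least some $c_\mu>0$. If the $x_j$ lie outside of the Seifert pieces and $\dim X<3$ then they lie in necks or far out in hyperbolic cusps. In that case
\begin{equation}\label{tor}
x_j\ \text{lies on a $\pi_1$-injective torus or Klein bottle of diameter less than }2\mu.
\end{equation}

\begin{lemma}\label{free}
There is a $C$ so that every local symmetry $\xi$ of every blowdown limit satisfies $|\nabla\xi|\le Ct^{-1/2}|\xi|$. If $\dim X=2$ then $X$ has area at most $A_0t$ at time $t$.
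\end{lemma}

\begin{proof}
We can take $t=1$. By compactness, the first claim follows if no nonzero $\xi$ vanishes at the basepoint. Suppose that one does. Then $\operatorname{ad}\xi$ is both semisimple and nilpotent, so $\xi$ is central. The orbit of the basepoint lies in the zero set of $\xi$, which is a geodesic. Thus (\ref{cyc}) holds. There is another local symmetry that does not vanish at the basepoint, so $\dim X\le1$. Hence (\ref{tor}) holds too. For $\mu<r/2$ this is a contradiction.

If $\dim X=2$ then (\ref{cyc}) holds with a uniform $r$ over any compact $X'\subset X$. For $\mu<r/2$, the part of $M$ over $X'$ therefore lies in the Seifert pieces when $j$ is large. So $\area(X')\le(1+C\mu)A_0$. Let $\mu\to0$.
\end{proof}

\section{Reduction to a Surface}\label{s3}

In this section we write out the flow of a metric with one local symmetry, and we classify the solutions that occur as blowdown limits.

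\subsection{The flow equations}

Put $\tau=\log t$. A prime will denote $d/d\tau$. Write a family of metrics with a nowhere-zero Killing field $\xi$ as
\[
b(t)=t\,h+e^{2u}\omega^2,\qquad d\omega=t^{1/2}e^{-u}f\,dA .
\]
Here $e^u=|\xi|$, $\omega$ is the connection form, and $h$ is a metric on the base, with area form $dA$ and scalar curvature $R$. Derivatives, norms and integrals on the base refer to $h$. The form $du$ and the function $f^2$ are globally defined even if $\xi$ is not. Put
\[
P=|\nabla u|^2,\qquad Q=R+1-P-\tfrac12f^2,\qquad \Box=\partial_\tau-\Delta .
\]
The $H^2\times\R$ soliton has $P=Q=f=0$. We have $t|\nabla\xi|^2/|\xi|^2=2P+\frac12f^2$, and $\nabla^2\xi$ is a contraction of $\Rm\otimes\xi$. Hence a bound on $P+f^2$, together with bounds on the curvature of $b(t)/t$ and its derivatives, gives bounds on $R$, $du$, $f$ and their derivatives.

After pulling back by the flow of $-\nabla u$, the Ricci flow equation becomes \cite[(4.10)]{L10}
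\begin{align}
\partial_\tau h&=-(R+1-f^2)h+2\,du\otimes du,\qquad \Box u=-\tfrac12f^2,\label{hu}\\
\partial_\tau\big(e^{\tau/2-u}f\,dA\big)&=e^{\tau/2}\dv\big(e^{-2u}\nabla(e^uf)\big)\,dA.\label{F}
\end{align}
Without the pullback, $\partial_\tau h$ has the additional term $2\nabla^2u$. The variation formula for scalar curvature and Bochner's formula give
\begin{align}
\partial_\tau dA&=-(Q-\tfrac12f^2)\,dA,\label{dA}\\
\Box f&=\big(\tfrac12+R+2\Delta u-2P-\tfrac32f^2\big)f,\label{f}\\
\Box P&=P-2|\nabla^2u|^2-2P^2-f^2P-2f\langle\nabla f,\nabla u\rangle,\label{P}\\
\Box R&=R+R^2-Rf^2-2RP+2(\Delta u)^2-2|\nabla^2u|^2-\Delta(f^2).\notag
\end{align}
Combining the last three equations,
\begin{equation}\label{Q}
\Box Q=Q-1+(Q-1-\tfrac12f^2)^2+P^2+2(\Delta u-\tfrac12f^2)^2+|\nabla f+f\nabla u|^2-\Delta(f^2).
\end{equation}
For $f=0$ these are List's formulas; see \cite[Section 2.1]{LS}.

When the base is a closed orbifold $B$ and $u$ is globally defined, let $\overline u$ be the mean of $u$ and put
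\[
E=\int P,\qquad V=\int(u-\overline u)^2,\qquad y=\int(R+1)=\area(B)+4\pi\chi(B).
\]
Since $\int(2|\nabla^2u|^2+RP)=2\int(\Delta u)^2$, we obtain
\begin{align}
E'&=-\int\big(2(\Delta u)^2+P^2\big)+\int f^2\Delta u,\label{E}\\
V'&=-2E-\int(u-\overline u)^2(Q-\tfrac12f^2)-\int(u-\overline u)f^2,\label{V}\\
y'&=-\int(Q-\tfrac12f^2)=E-y+\int f^2.\label{y}
\end{align}
We write $Q=Q_+-Q_-$ for the decomposition into positive and negative parts.

\subsection{Proof of Theorem \ref{Cthm}}

Pass to a blowdown limit. By Lemma \ref{free} and Shi's estimates, we get a solution of (\ref{hu})--(\ref{F}) on $X$ for $\tau\in\R$. Its slices are complete with area at most $A_0$, and $R$, $du$, $f$ and their derivatives are uniformly bounded. We can therefore integrate by parts freely. In particular $a_0=-\int R$ is independent of $\tau$, because $\partial_\tau(R\,dA)$ is a divergence.

Consider functions $\rho$ on $X$ that lie between positive constants and have bounded derivatives of all orders. Put
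\[
{\mathcal G}(\tau,\rho)=\int\Big(\frac{|\nabla\rho|^2}{\rho}+\rho\,(Q-1+\log\rho)\Big),\qquad
m(\tau)=-\inf_\rho{\mathcal G}(\tau,\rho),\qquad n(\tau)=\int e^{-Q}.
\]
Testing with $\rho=1$, and using $-\rho(Q-1+\log\rho)\le e^{-Q}\le1-Q+CQ^2$, gives
\begin{equation}\label{sand}
a_0+\int(P+\tfrac12f^2)\ \le\ m\ \le\ n\ \le\ a_0+\int(P+\tfrac12f^2+CQ^2).
\end{equation}
Thus $m$ and $n$ are bounded.

The quantity ${\mathcal G}+2\int\rho$ is $4\pi$ times the modified ${\mathcal W}_+$-functional of \cite{L10}. If $\partial_\tau\rho=-\Delta\rho+(Q-\frac12f^2)\rho$ then $\int\rho$ is constant, and \cite[(4.63)]{L10} gives ${\mathcal G}'\ge\frac12\int f^2\rho$. That formula comes from a local computation and integration by parts, so it holds on $X$.

In the definition of $m$ we may require $\rho\ge c_0$, for a fixed $c_0>0$. Indeed, choose $c_0$ so that $\rho(Q-1+\log\rho)$ is decreasing in $\rho\in(0,2c_0]$. Let $\phi$ be smooth with $\phi\ge c_0$, $0\le d\phi/d\rho\le1$ and $\phi(\rho)=\rho$ for $\rho\ge2c_0$. Then $\phi(\rho)\ge\rho$, and replacing $\rho$ by $\phi(\rho)$ does not increase ${\mathcal G}$.

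Start from such a $\rho$ at time $\tau_2$ and solve the equation for $\rho$ backward, to a time $\tau_1\in[\tau_2-1,\tau_2]$. By the maximum principle $\rho\ge c$ on this interval. Hence
\[
m(\tau_1)-m(\tau_2)\ \ge\ c\int_{\tau_1}^{\tau_2}\!\!\int f^2\,d\tau .
\]
So $m$ is nonincreasing and $\int f^2$ is integrable over $\tau\in\R$. Next, (\ref{dA}) and (\ref{Q}) give
\begin{align}\label{n}
n'&\le-\int e^{-Q}\Big(|\nabla Q|^2-2f\langle\nabla f,\nabla Q\rangle+(Q-\tfrac12f^2)^2+\tfrac12f^2+P^2\Big)\\
&\le-c\int(Q^2+P^2)+C\int f^2.\notag
\end{align}
Therefore $\int(Q^2+P^2+f^2)$ is integrable over $\R$, and tends to zero along some sequence $\tau_i\to-\infty$. By (\ref{sand}) and the area bound, $m(\tau_i)\to a_0$ and $n(\tau_i)\to a_0$. As $m$ is nonincreasing, $m\le a_0$ at all times. Now (\ref{sand}) forces $P=f=0$. Then $n\ge a_0$ and (\ref{n}) force $Q=0$. Thus $R=-1$, and the limit is locally the $H^2\times\R$ soliton.

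It remains to pass to $\widetilde M$. Let $X'$ be $X$ with its cusps truncated far out, and let $M_j'\subset M$ be the Seifert manifold over $X'$. Fix a small $\mu$. Unit balls centered on $\partial X'$ have area less than $c_\mu$, so the points of $\partial M_j'$ satisfy (\ref{tor}). A product neighborhood of each boundary torus thus contains a $\pi_1$-injective torus or Klein bottle. It follows that the boundary tori, and hence $M_j'$, are $\pi_1$-injective in $M$.

Suppose that there were geodesic loops of bounded length at $x_j$ that are contractible in $M$. For $X'$ large they are contractible in $M_j'$. Contracting their projections in the hyperbolic orbifold $X'$ deforms them, through loops of bounded length, to multiples of the fiber. These multiples are trivial, as the fiber has infinite order. So the loops contract through loops of bounded length. The limit has nonpositive curvature, so the conjugate radius at $x_j$ tends to infinity, and lifting the contractions by $\exp_{x_j}$ gives a contradiction. Hence the injectivity radius of $\widetilde M$ at $\widetilde x_j$ tends to infinity. The lifted flows therefore converge to $(H^2\times\R,2t\,g_{hyp}+g_\R)$. \qed

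\section{Asymptotic Circle Symmetry}\label{s4}

In this section $M$ has a fixed Seifert fibration. It is given by a local circle action, whose generator $\xi$ has period $2\pi$ and is defined up to sign. Let $\Av$ denote averaging over the action. We follow the scheme of \cite{L26}, which alternates Ricci-DeTurck flow with averaging. For circles, the maximum principle keeps the fibers short, so the scheme only has to be started once.

\begin{proposition}\label{sym}
Given $K$, there are $\sigma_*>0$ and constants $C_N$ with the following property. Let $g(t)$, $t\in[1,T)$, $T\le\infty$, be a Ricci flow on $M$ with $t|\Rm|\le K$. Let $b_0$ be an invariant metric with $|\nabla^j\Rm(b_0)|\le K$ for $j\le30$. Suppose that
\[
\|g(1)-b_0\|_{C^{30}(b_0)}\le\sigma\le\sigma_*,\qquad |\xi|_{b_0}\le\sigma_*.
\]
Then there are diffeomorphisms $\psi_t$ and invariant metrics $b(t)$, continuous and piecewise smooth in $t\in[1,T)$, with $b(1)=\Av g(1)$ and $|\xi|_{b(t)}\le3\sigma_*$, so that for all $N$,
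\begin{equation}\label{err}
\big\|t^{-1}(\psi_t^*g(t)-b(t))\big\|_{C^{20}}+\big\|\partial_tb+2\Ric(b)\big\|_{C^{20}}\ \le\ C_N\,\sigma\,t^{-N}.
\end{equation}
The norms are taken with respect to $b(t)/t$.
\end{proposition}

\begin{proof}
We use the standard short-time estimates; see \cite{Shi} and \cite[Appendix A]{BK}. There is a $q=q(K)>1$ so that a metric $\beta(1)$ with $|\Rm|\le2K$ has a Ricci flow $\beta(t)$ on $[1,q]$ with $|\Rm|\le4K$. If $k(1)$ is small in $C^0$ then the Ricci-DeTurck flow $\beta(t)+k(t)$ with background $\beta(t)$ exists on $[1,q]$. It is a pullback of the Ricci flow starting from $\beta(1)+k(1)$. For each $j$,
\begin{equation}\label{smooth}
|\nabla^j\Rm(\beta(q))|\le C(j,K),\qquad \|k(q)\|_{C^j}\le C(j,K)\,\|k(1)\|_{C^0}.
\end{equation}
If $\Rm(\beta(1))$ is bounded in $C^{30}$ and $k(1)$ is small in $C^{30}$ then also
\begin{equation}\label{pers}
\|k(t)\|_{C^{22}}+\|\partial_tk(t)\|_{C^{20}}\le C\|k(1)\|_{C^{30}}\quad\text{for }t\in[1,q].
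\end{equation}
These estimates follow from the maximum principle for $|k|^2$ and from parabolic estimates on balls lifted by the exponential map. They do not involve the injectivity radius.

Put $t_i=q^i$. We construct invariant Ricci flows $\beta_i$ and Ricci-DeTurck flows $\beta_i+k_i=\psi_t^*g$ on $[t_i,t_{i+1}]$. Start with $\beta_0(1)=b_0$ and $k_0(1)=g(1)-b_0$. At time $t_{i+1}$ restart with
\[
\beta_{i+1}=\beta_i+\Av k_i,\qquad k_{i+1}=k_i-\Av k_i .
\]
Let $s_i=\sup|k_i|_{\beta_i}$ and $l_i=\sup|\xi|_{\beta_i}$, both at time $t_i$. We apply (\ref{smooth}) and (\ref{pers}) after rescaling by $t_i^{-1}$.

Along $\beta_i$ we have $(\partial_t-\Delta)|\xi|^2=-2|\nabla\xi|^2$. So $|\xi|_{\beta_i}\le l_i$ on $[t_i,t_{i+1}]$, and $l_{i+1}\le(1+Cs_i)l_i$. In the rescaled metric $|\xi|\le q^{-i/2}l_i$ and $|\nabla^2\xi|\le C|\xi|$, so $|\nabla\xi|\le Cq^{-i/2}l_i$ by interpolation. Since the action is isometric for $\beta_i$, (\ref{smooth}) gives
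\[
s_{i+1}\le2\pi\sup|{\mathcal L}_\xi k_i(t_{i+1})|\le Cq^{-i/2}l_is_i .
\]
If $\sigma_*$ is small then by induction $l_i\le2\sigma_*$ and $s_{i+1}\le\frac12q^{-i/2}s_i$. The induction can continue as long as $t_{i+1}<T$. Indeed, after rescaling, $\beta_{i+1}(t_{i+1})$ is $Cs_i$-close in $C^{30}$ to a pullback of $g(t_{i+1})$, so its curvature is at most $2K$. Its curvature derivatives are bounded by (\ref{smooth}).

We conclude that $s_i\le C_N\sigma t_i^{-N}$ for every $N$. Put $b=\beta_i+\Av k_i$ on $[t_i,t_{i+1}]$. This family is continuous, and (\ref{pers}) gives (\ref{err}).
\end{proof}

\begin{remark}\label{approx}
Define $h,u,f$ from $b(t)$ as in Section \ref{s3}. On a time interval where $P+f^2$ is bounded, $R$, $du$ and $f$ are bounded in $C^{10}$. Equations (\ref{hu}) and (\ref{dA})--(\ref{Q}) then hold up to errors that are $O(\sigma e^{-N\tau})$ in $C^{10}$, for every $N$. So does (\ref{F}), after division by $e^{\tau/2-u}dA$.
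\end{remark}

\section{Convergence Arguments}\label{s5}

In this section we prove Theorem \ref{A}. We first find one time at which Proposition \ref{sym} applies. We then derive integral estimates which do not involve the diameter. Finally, we show that a spectral gap at a single late time forces $E$ to be very small at that time, and that the flow converges from there.

\subsection{Finding the fibration}

\begin{proposition}\label{fib}
Suppose that $\diam(M,\widehat g(t_j))=o(\log t_j)$ for some $t_j\to\infty$. Fix a small $\mu$. Then for large $j$, the metric $g'$ of Theorem \ref{bam} at time $t_j$ is invariant under a local circle action without fixed points on all of $M$. The lengths of its orbits tend uniformly to zero as $j\to\infty$.
\end{proposition}

\begin{proof}
If there is no neck then $M$ is a single Seifert piece and we are done. Otherwise $M$ contains an incompressible torus. Let $a(t)$ be the least $g(t)$-area in its homotopy class. It is attained by a branched minimal immersion \cite{SY}. We use Hamilton's argument \cite{H}. By the Gauss equation and the Gauss-Bonnet theorem, the area of this immersion has time derivative at most $-\frac12\int R_{g(t)}$. Since $R_{g(t)}\ge-\frac{3}{2(t-1)}$, we get $da/dt\le\frac{3a}{4(t-1)}$ in the sense of forward differences. So $a(t)=O(t^{3/4})$.

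By Loewner's inequality, $(M,\widehat g(t))$ has a noncontractible loop of length $O(t^{-1/8})$. By \cite{CGT}, a unit ball centered on it has volume $O(t^{-1/8})$. Volume comparison and the diameter hypothesis give
\[
\vol(M,\widehat g(t_j))\le t_j^{-1/8+o(1)}.
\]
In particular there are no hyperbolic pieces.

Let $S$ be a torus between a neck and a Seifert piece. It is flat. The volume of the neck is at least $c\area(S)$, so $\area(S)\le t_j^{-1/8+o(1)}$. The circle acts on $S$ by translations, and its orbit $\gamma$ has length tending to zero. By compactness, (\ref{cyc}) holds with a uniform $r$ on the Seifert pieces. So a loop in $S$ which is not a multiple of $\gamma$ has length at least $c$. Hence $\gamma$ has length at most $C\area(S)$.

Suppose that the neck is $T^2\times I$, and consider the circle subgroup of $T^2$ determined by $\gamma$. The interval $I$ has length $o(\log t_j)$ and the tori have bounded second fundamental form. So all orbits of this subgroup have length at most $t_j^{-1/8+o(1)}$. At the other end of the neck, the only short primitive classes are the two orientations of the Seifert fiber. Thus both ends determine the same subgroup. For a twisted neck, the same argument on the double cover shows that the deck involution preserves the subgroup, so its action descends to a local action.

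The Killing fields on the two sides of $S$ agree along $S$, up to sign, and commute with the normal exponential map. They therefore fit together smoothly.
\end{proof}

\begin{remark}
It follows that if $M$ has no Thurston type then every immortal flow on $M$ has $\diam(M,g(t))\ge c\sqrt t\log t$ for large $t$.
\end{remark}

Assume (\ref{hyp}) for the rest of this section. Choose $K$ using Theorem \ref{bam} and Shi's estimates. Then choose $\mu$ small and $j$ large. After rescaling $t_j$ to be $1$, which does not affect (\ref{hyp}), Proposition \ref{sym} applies with $T=\infty$. The base orbifold $B$ has $\chi(B)<0$, since $M$ is aspherical and is not of type $\R^3$ or $\Nil$.

The function $P+f^2$ is bounded. To see this, note that $|\xi|+|\nabla\xi|\to0$ uniformly with respect to $b(t)/t$, by interpolation. Given $x_j\in M$ and $t_j\to\infty$, divide $\xi$ by the value of $|\xi|+|\nabla\xi|$ at $(x_j,t_j)$. A subsequence converges to a nonzero Killing field on a blowdown limit. It is a local symmetry, since its flow is a limit of flows of $\xi$ for times in $2\pi\Z$, and these lift to local deck transformations. Lemma \ref{free} now gives the bound. Hence Remark \ref{approx} applies for all $\tau\ge0$.

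\subsection{Integral estimates}

\begin{lemma}\label{int}
As $\tau\to\infty$, we have $\int f^2=O(e^{-\tau/2})$ and $\int Q_-=O(e^{-\tau/4})$. The quantities $E$, $\area(B)$, $1/\area(B)$ and $\int u^{2p}$, for each positive integer $p$, are bounded.
\end{lemma}

\begin{proof}
As $\partial_\tau h$ and $\partial_\tau u$ are bounded, $|u|=O(\tau)$ and $\area(B)=O(e^{C\tau})$. So the errors in Remark \ref{approx} contribute $O(e^{-N\tau})$, for every $N$, to the formulas below.

By (\ref{F}) and Kato's inequality, $\int e^{\tau/2-u}|f|$ is bounded. Since $u$ is bounded above and $f$ is bounded, $\int f^2=O(e^{-\tau/2})$. Then (\ref{E}) bounds $E$ and (\ref{y}) bounds the area from above. The Gauss-Bonnet theorem bounds it from below.

By (\ref{Q}), $\Box Q\ge Q^2-Q-Cf^2-\Delta(f^2)$ up to the error. Multiplying by $-2Q_-$ and using (\ref{dA}),
\[
\Big(\int Q_-^2\Big)'\le\int\big(-2|\nabla Q_-|^2-4f\langle\nabla f,\nabla Q_-\rangle-2Q_-^2-Q_-^3\big)+Ce^{-\tau/2}\le-2\int Q_-^2+Ce^{-\tau/2}.
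\]
This gives the estimate for $Q_-$. Finally, $(\int u^{2p})'\le\int u^{2p}Q_-+C_p\tau^{2p}e^{-\tau/2}=O(\tau^{2p}e^{-\tau/4})$.
\end{proof}

Let $D(\tau)=\diam(B,h(\tau))$. We need two consequences of volume comparison. First, a ball of radius $r\le1$ has area at least $ce^{-CD}r^2$. As $P$, $Q$ and $f^2$ are uniformly bounded and Lipschitz,
\begin{equation}\label{sup}
\sup w\le Ce^{CD}\Big(\int w\Big)^{1/3}\qquad\text{for }w=P,\ Q_-,\ |Q|,\ f^2 .
\end{equation}
Second, if the Gauss curvature is at least $-\kappa^2$ then
\begin{equation}\label{poin}
V\le2D^2\cosh(\kappa D/2)\,E .
\end{equation}
This is the segment inequality of Cheeger and Colding \cite{CC}; we recall the argument because the exponent matters. Bound $(u(x)-u(x'))^2$ by $D$ times the integral of $P$ along a minimal geodesic, and split the geodesic in half. On the half farther from $x$, integrate over $x'$ in polar coordinates about $x$. The ratio of the Jacobians at radii $d$ and $s\in[d/2,d]$ is at most $\sinh(\kappa d)/\sinh(\kappa d/2)\le2\cosh(\kappa D/2)$. The other half is symmetric. This gives $2\area(B)V\le4D^2\cosh(\kappa D/2)\area(B)E$.

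By (\ref{hyp}), there are $\beta<2\sqrt2$ and a sequence of times $\tau_0\to\infty$ with $D(\tau_0)\le\beta\log\tau_0$. At these times $\sup Q_-\to0$, by Lemma \ref{int} and (\ref{sup}). Since $R\ge-1-Q_-$, we can take $\kappa=2^{-1/2}+o(1)$ in (\ref{poin}). Hence there is a $\theta<1$ so that eventually
\begin{equation}\label{gap}
V(\tau_0)\le\tau_0^\theta E(\tau_0).
\end{equation}

We have no control on $D$ before time $\tau_0$. To propagate (\ref{gap}) backward, we adapt the logarithmic convexity method of Agmon and Nirenberg \cite{AN}. We write $O(\tau_0^{-\infty})$ for a quantity that is $O(\tau_0^{-N})$ for every $N$.

\begin{proposition}\label{freq}
Along the above sequence, $E(\tau_0)=O(\tau_0^{-\infty})$.
\end{proposition}

\begin{proof}
Suppose that $E(\tau_0)\ge\tau_0^{-N}$ along a subsequence. We work on $J=[\tau_0/2,\tau_0]$ and put $\Lambda=\tau_0^{1/2}$. By Lemma \ref{int}, the integral of $(u-\overline u)^2$ over the set $\{(u-\overline u)^2>\Lambda\}$ is at most $C_p\Lambda^{1-p}$ for every $p$. Hence $\int(u-\overline u)^2Q\le\Lambda\int Q+O(\tau_0^{-\infty})$. From (\ref{E})--(\ref{y}), the following relations hold on $J$ up to errors $O(\tau_0^{-\infty})$:
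\begin{equation}\label{ode}
E'\le-2\int(\Delta u)^2,\qquad V'\ge-2E+\Lambda y',\qquad y'=E-y,\qquad y\ge E .
\end{equation}
In particular $E$ and $y$ are at least $\frac12\tau_0^{-N}$ on $J$. Put
\[
W(\tau)=2\tau_0^\theta E(\tau_0)+2\int_\tau^{\tau_0}E(s)\,ds,\qquad U=W+\Lambda y,\qquad Z=W/E .
\]
Both $W$ and $U$ lie between $\tau_0^{-N}$ and $C\tau_0$. Integrating the second relation in (\ref{ode}) and using (\ref{gap}) gives $V\le U$. Also,
\[
-U'=2E+\Lambda(y-E)+O(\tau_0^{-\infty})\ge2y-O(\tau_0^{-\infty})\ge y,
\]
so $\int_Jy/U\,d\tau\le C\log\tau_0$.

Since $E=-\int(u-\overline u)\Delta u$, we have $\int(\Delta u)^2\ge E^2/U$. Therefore
\[
Z'=-2-\frac{WE'}{E^2}\ge-2+\frac{2W}{U}-O(\tau_0^{-\infty})=-\frac{2\Lambda y}{U}-O(\tau_0^{-\infty}).
\]
Integrating back from $\tau_0$ gives $Z\le2\tau_0^\theta+C\tau_0^{1/2}\log\tau_0$ on $J$. But $(\log W)'=-2/Z$, so
\[
\frac{\tau_0}{2\tau_0^\theta+C\tau_0^{1/2}\log\tau_0}\ \le\ \log\frac{W(\tau_0/2)}{W(\tau_0)}\ \le\ C\log\tau_0 .
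\]
This is false for large $\tau_0$.
\end{proof}

\subsection{Proof of Theorem \ref{A}}

For types $\R^3$, $\Nil$ and $\Sol$ the conclusions are those of \cite[Theorem 1.1]{L26}, and for type $H^3$ they follow from Theorem \ref{bam}. So we continue in the above setting.

Put $E_1=E+e^{-\tau/4}$. Take a large $\tau_0$ from the sequence, and let $[\tau_0,\tau_1)$ be the maximal interval on which $D<D(\tau_0)+1$. On this interval, (\ref{poin}) gives $\int(\Delta u)^2\ge\tau_0^{-C}E$. By (\ref{E}) and (\ref{sup}),
\[
E_1'\le-\tau_0^{-C}E_1,\qquad \sup(P+Q_-+f^2)\le\tau_0^CE_1^{1/3}.
\]
From (\ref{hu}) we get $\partial_\tau h\le\tau_0^CE_1^{1/3}h$. Here $C$ is independent of $\tau_0$. Hence
\[
h(\tau)\le\exp\big(3\tau_0^{2C}E_1(\tau_0)^{1/3}\big)\,h(\tau_0)=\big(1+O(\tau_0^{-\infty})\big)h(\tau_0),
\]
by Proposition \ref{freq}. For large $\tau_0$ this gives $D\le D(\tau_0)+\frac12$ on $[\tau_0,\tau_1)$. So $\tau_1=\infty$.

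Fix such a $\tau_0$. Then $D$ is bounded and $E$ decays exponentially in $\tau$. By (\ref{y}) so does $y$, and hence so does $\int|Q|\le y+2\int Q_-$. By (\ref{sup}) and (\ref{hu}), $\partial_\tau h$ decays exponentially in $C^0$. Thus $h(\tau)$ converges exponentially to a metric $h_\infty$ on $B$.

The fibers have length $O(t^{-1/2})$ with respect to $b(t)/t$. By (\ref{err}), $(M,\widehat g(t))$ converges to $(B,h_\infty)$ at a rate $O(t^{-c})$. Theorem \ref{Cthm} shows that this limit has curvature $-\frac12$, and gives the limit on $\widetilde M$. \qed

\section{Flows That Pinch a Geodesic}\label{s6}

In this section we prove Theorem \ref{Bthm}. We construct flows whose base stays nearly hyperbolic for all time. We then reduce their long-time behavior to differential inequalities for $E$, $V$, $y$ and the length of one geodesic.

\subsection{The initial metrics}

Let $M\to\Sigma$ be the circle bundle, and fix an essential separating simple closed curve $\gamma\subset\Sigma$. Vary the length of $\gamma$ and keep the other Fenchel-Nielsen coordinates fixed. This gives a small $\ell_*>0$ and metrics $h_0$ with $R=-1$, in which $\gamma$ has arbitrarily small length $\ell_0$ and all other primitive closed geodesics are longer than $3\ell_*$. Until Subsection \ref{last}, constants depend only on $M$ and $\ell_*$.

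Let $r$ be the signed $h_0$-distance from $\gamma$. Fix a smooth odd function $\phi$ with $\phi=\frac12$ on $[1,\infty)$ and $\phi^2+(d\phi/dr)^2\le1$. Let $\omega_0$ be a connection form whose curvature is a constant multiple of the area form. For $s\in[0,1]$, put
\[
b_0^s=h_0+\lambda^2e^{2s\delta\phi(r)}\omega_0^2 .
\]
We consider Ricci flows with $\|g(1)-b_0^s\|_{C^{30}(b_0^s)}<\sigma$. The positive parameters $\delta$, $\ell_0$, $\eta$, $\lambda$, $\sigma$ are chosen in this order, each sufficiently small in terms of the previous ones. The role of $\eta$ is given in the next lemma.

We subtract the constant $\log\lambda$ from $u$, which does not affect the equations. We will treat $f^2$ as an error term, and from now on we put $Q=R+1-P$.

\begin{lemma}\label{trap}
Each such flow is immortal and satisfies the hypotheses of Proposition \ref{sym}. For all $\tau\ge0$,
\begin{equation}\label{tr}
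P+u^2\le2\delta^2,\qquad|R+1|\le10\delta^2,\qquad f^2\le\eta e^{-\tau/2}.
\end{equation}
Equations (\ref{hu}), (\ref{dA}) and (\ref{P})--(\ref{y}) hold with $f$ replaced by $0$, up to errors $O(\eta e^{-\tau/2})$.
\end{lemma}

\begin{proof}
Choose $K$ larger than twice the $C^{30}$-norms of the curvature tensors of the $b_0^s$, and larger than twice the value of $t|\Rm|$ on the $H^2\times\R$ soliton. It can be taken independent of the parameters. Consider the maximal time interval on which $t|\Rm(g)|\le K$, so that $b(t)$ is defined, and on which
\[
P+u^2\le3\delta^2,\qquad|R+1|\le20\delta^2,\qquad|f|\le1 .
\]
By Remark \ref{approx} and interpolation, $|\nabla^2u|\le C\delta^{1/2}$. So the coefficient of $f$ in (\ref{f}) is at most $-\frac13$, and $|f|\le C(\lambda+\sigma)e^{-\tau/3}$. Interpolating with the $C^{10}$-bound gives
\[
\|f^2\|_{C^2}\le C(\sup f^2)^{4/5}\le\eta e^{-\tau/2}.
\]
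This proves the statement about the equations. Up to errors $O(\eta e^{-\tau/2})$, and using $(\Delta u)^2\le2|\nabla^2u|^2$, we now have
\[
\Box(P+u^2)\le0,\qquad\Box Q\ge Q^2-Q,\qquad\Box(Q+2P)\le Q^2+4P-(Q+2P).
\]
Initially $P+u^2\le\delta^2+\eta$ and $|R+1|\le\eta$. The maximum principle gives, in turn, $P+u^2\le2\delta^2$, $Q\ge-2\delta^2$ and $Q+2P\le10\delta^2$. This is (\ref{tr}). It also shows that the curvature tensor of $b(t)/t$ is within $C\delta^{1/2}$ of that of the soliton, so $t|\Rm(g)|\le\frac34K$. All of the defining inequalities have been improved. Hence the interval is $[1,\infty)$.
\end{proof}

Put $\epsilon(\tau)=(E(0)+\eta)e^{-\tau/2}$. Kato's inequality, (\ref{dA}) and the inequality for $\Box Q$ give $(\int Q_-)'\le-\int Q_-+C\eta e^{-\tau/2}$. Initially $\int Q_-\le E(0)+C\eta$. Thus
\begin{equation}\label{Qm}
\int Q_-\le C\epsilon,\qquad y=E+\int Q\ge E-C\epsilon .
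\end{equation}
By (\ref{V}), $V'\le-2E+C\epsilon$. So $V$ has a limit $V_\infty$, and
\begin{equation}\label{tot}
\int_\tau^\infty(E+\epsilon)\,d\tau\le C\big(V(\tau)+\epsilon(\tau)\big)\le C\delta^2 .
\end{equation}
Since $E'\le C\epsilon$, it follows that $E\to0$. Then $y\to0$ by (\ref{y}).

\subsection{The collar}

Let $\overline h(\tau)$ be the metric with $R=-1$ which is conformal to $h(\tau)$. The maximum principle for the conformal factor gives
\begin{equation}\label{conf}
\min|R|\cdot h\le\overline h\le\max|R|\cdot h .
\end{equation}
Let $L\le3\ell_*$ be the $\overline h$-length of a primitive closed geodesic, which is simple as $\ell_*$ is small. Gardiner's formula \cite{G} gives $|L'|\le C\int|\nu|\Theta$. Here $\nu$ is the trace-free part of $\partial_\tau h$, and $\Theta$ is the sum of $\cosh^{-2}(d/\sqrt2)$ over the distances $d$ to the lifts of the geodesic to the universal cover. Unfolding gives $\int\Theta\le CL$. The lifts have disjoint collars of definite width, so comparing the sum with an integral gives $\Theta\le C$. As $|\nu|\le C(P+\epsilon)$,
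\begin{equation}\label{len}
|L'|\le C(E+\epsilon),\qquad|L'|\le C(\sup P+\epsilon)L\le C\delta^2L .
\end{equation}

Let $\ell(\tau)$ be the $\overline h$-length of the geodesic in the class of $\gamma$. By (\ref{tot}) and (\ref{len}), $\ell\le C\delta^2$ at all times, while all other primitive closed geodesics stay longer than $\ell_*$. Moreover $\ell$ has a limit $\ell_\infty$, and for each $\tau$,
\begin{equation}\label{crit1}
\ell_\infty\ge\ell(\tau)-CV(\tau)-C\epsilon(\tau).
\end{equation}

By the collar lemma \cite[Chapter 4]{Bu}, $(\Sigma,\overline h)$ is the union of a collar and two connected surfaces $\Sigma_\pm$. The surfaces $\Sigma_\pm$ range over a precompact family. The collar is $[-a,a]\times\R/2\pi\Z$ with metric $\varrho(x)^2(dx^2+d\vartheta^2)$, where $a\asymp1/\ell$ and $\varrho(x)\asymp(1+a-|x|)^{-1}$. As the curvature is $-\frac12$,
\begin{equation}\label{diam}
\diam(\Sigma,\overline h)=2\sqrt2\,\log(1/\ell)+O(1).
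\end{equation}

\begin{lemma}\label{col}
Put $H=\int(\Delta u)^2$. Then
\[
\ell V\le CE,\qquad E\le C(\ell V+H),\qquad VE\le C\Big(H+\int P^2\Big).
\]
\end{lemma}

\begin{proof}
By (\ref{conf}) we can compute with $\overline h$. Let $v(x)$ be the $\vartheta$-average of $u$ on the collar, extended continuously by constants to $\Sigma_\pm$. Put $w=u-v$. It has mean zero on each circle of the collar, including $\partial\Sigma_\pm$. So $\int w^2\le C\int|\nabla w|^2$ and $\int\langle\nabla v,\nabla w\rangle=0$. Then $\int|\nabla w|^2=-\int w\Delta u$, which gives
\[
\int(w^2+|\nabla w|^2)\le C\min(E,H).
\]
The oscillation of $v$ is at most $C(aE)^{1/2}$. This proves the first inequality.

Put $p=v_x(0)$. Hardy's inequality on each half of the collar gives
\[
\int_{-a}^a(v_x-p)^2dx\le4\int_{-a}^a(1+a-|x|)^2v_{xx}^2\,dx\le CH .
\]
Hence $E\le C(ap^2+H)$. We estimate $ap^2$ in two ways. First, $(v(a)-v(-a))^2\le C(V+\int w^2)$, because $\Sigma_\pm$ have definite area. So
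\[
ap^2\le Ca^{-1}(v(a)-v(-a))^2+CH\le C(\ell V+H),
\]
which proves the second inequality. Next, the set $\{|x|\le a/2\}$ has area $O(\ell)$. So
\[
ap^2\le C\int_{|x|\le a/2}P+CH\le C\Big(\ell\int P^2\Big)^{1/2}+CH .
\]
Multiplying by $V\le1$ and using the first inequality gives $VE\le C(VE\int P^2)^{1/2}+CH$. The third inequality follows.
\end{proof}

Since $E\to0$, the lemma gives $\ell_\infty V_\infty=0$. With (\ref{E}) it also gives
\begin{equation}\label{key}
E'\le-cVE+C\epsilon .
\end{equation}
From (\ref{V}), (\ref{y}) and (\ref{Qm}), we have $(V^2)'\ge-4VE-\int Q_+-C\epsilon$ and $-y'\ge\int Q_+-C\epsilon$. Therefore $(V^2-\frac4cE-y)'\ge-C\epsilon$, with $c$ as in (\ref{key}). So for each $\tau$,
\begin{equation}\label{crit2}
V_\infty^2\ge V(\tau)^2-CE(\tau)-y(\tau)-C\epsilon(\tau).
\end{equation}

\begin{lemma}\label{slow}
If $\ell_\infty=0$ then as $\tau\to\infty$, we have $\epsilon=O(\ell^4)$ and $E+|y|+\int|Q|=O(\ell V+\ell^4)$.
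\end{lemma}

\begin{proof}
By (\ref{E}) and Lemma \ref{col}, $E'\le-2c_1E+C\ell V+C\epsilon$ for some $c_1\in(0,1]$. Put $G=E+c_1y$. Using (\ref{y}), (\ref{Qm}), (\ref{V}) and (\ref{len}),
\[
G'\le-c_1G+C_1\ell V+C\epsilon,\qquad(\ell V)'\ge-C_1\delta^2\ell V-2\ell G-C\epsilon,\qquad\ell'\ge-C_1\delta^2\ell,
\]
for some $C_1$. Also $G\ge-C\epsilon$. We take $\delta$ so that $C_1\delta^2\le c_1/8$. Then $e^{-c_1\tau/2}=O(\ell^4)$, and so $\epsilon=O(\ell^4)$. Put $G_1=G-(4C_1/c_1)\ell V$. Once $\ell$ is small, $G_1'\le-\frac{c_1}{2}G_1+C\epsilon$. Decreasing $c_1$ at the outset so that $c_1<1$, we get $G_1\le O(e^{-c_1\tau/2})$. Thus $G\le O(\ell V+\ell^4)$, and the lemma follows from (\ref{Qm}).
\end{proof}

Let $\iota(x,\tau)$ be the injectivity radius of $h(\tau)$ at $x$. By (\ref{conf}), $c\ell\le\iota\le C$, and $\iota$ changes by a bounded factor over bounded distances. A ball of radius $r\le1$ about $x$ has area at least $c\iota r^2$. As in (\ref{sup}),
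\begin{equation}\label{pt}
(P+|Q|)^3(x)\le\frac{C}{\iota(x)}\Big(E+\int|Q|\Big).
\end{equation}

\subsection{Proof of Theorem \ref{Bthm}}\label{last}

Constants in statements about large $\tau$ may now depend on the flow. By Proposition \ref{sym}, the ratio of $\diam(M,\widehat g(t))$ to $\diam(\Sigma,h(\tau))$ tends to one.

\medskip\noindent\emph{Part 2.} Take $s=1$ and any $g(1)$ in the $\sigma$-neighborhood of $b_0^1$. Then $V(0)\ge c\delta^2$, $E(0)\le C\ell_0$ and $y(0)\le C\eta$. As $\ell_0$ and $\eta$ are small compared to $\delta^4$, (\ref{crit2}) gives $V_\infty>0$. By (\ref{key}), $E$ decays exponentially. So does $\ell\le CE/V$. On the other hand $\ell\ge ce^{-C\delta^2\tau}$ by (\ref{len}). Thus $\log(1/\ell)\asymp\tau$, and part 2 follows from (\ref{conf}) and (\ref{diam}).

\medskip\noindent\emph{Part 1.} Take $g(1)=b_0^s$, so that $b(t)=g(t)$. On finite time intervals these flows depend continuously on $s\in[0,1]$. The sets $S_0=\{s:\ell_\infty>0\}$ and $S_1=\{s:V_\infty>0\}$ are disjoint. We have just seen that $1\in S_1$. For $s=0$ we have $V(0)=E(0)=0$, so (\ref{crit1}) gives $\ell_\infty\ge\ell_0-C\eta>0$. Thus $0\in S_0$.

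If $s\in S_0$ then the right-hand side of (\ref{crit1}) is positive at some large $\tau$, and it remains so for nearby $s$. So $S_0$ is open. In the same way, (\ref{crit2}) shows that $S_1$ is open. Hence there is an $s$ with $\ell_\infty=V_\infty=0$.

For this $s$ and large $\tau$, (\ref{crit1}), (\ref{crit2}) and Lemma \ref{slow} give $\ell\le CV$ and $V^2\le C(\ell V+\ell^4)$. So $V\asymp\ell$. By Lemmas \ref{col} and \ref{slow}, $E\asymp\ell^2$ and $\int|Q|\le C\ell^2$. Now $\ell'\ge-C\ell^2$ by (\ref{len}), while $V'\le-2E+C\epsilon\le-cV^2$. Therefore $\ell\asymp1/\tau$. By (\ref{pt}), $R\to-1$ uniformly. Then (\ref{conf}) and (\ref{diam}) give
\[
\diam(\Sigma,h(\tau))=(2\sqrt2+o(1))\log\tau ,
\]
which is part 1.

\medskip\noindent\emph{Part 3.} Take $g(1)=b_0^1$. We undo the pullback by the flow of $-\nabla u$, so that points of $M$ project to fixed points of $\Sigma$. Since $V_\infty>0$, Lemmas \ref{col} and \ref{slow} give $E\asymp\ell$ and $\int|Q|\le C\ell$ for large $\tau$. With (\ref{key}), this shows that
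\[
\ell(\tau_2)\le Ce^{-c(\tau_2-\tau_1)}\ell(\tau_1)\qquad\text{for large }\tau_1\le\tau_2 .
\]
Next, $|\partial_\tau h|\le C(P+|Q|+f^2+|\nabla^2u|)$. By (\ref{pt}) and interpolation, this is at most $C(\ell/\iota(x))^{1/12}$ on the ball $B(x,\iota(x))$. As $2\iota(x)$ is the length of the shortest noncontractible loop at $x$,
\[
|\partial_\tau\log\iota(x)|\le C(\ell/\iota(x))^{1/12}.
\]
The last two displays yield constants $\Lambda$ and $\tau_*$ with the following property. If $\iota(x)>\Lambda\ell$ at some time after $\tau_*$, then $\iota(x)/\ell$ stays so large that the geodesic in the class of $\gamma$ never again passes through $x$.

Such points $x$ form two disjoint open sets, according to the side of the geodesic on which they eventually lie. Both sets are nonempty, because $\ell\to0$. As $\Sigma$ is connected, there is a point $x_0$ with $\iota(x_0)\le\Lambda\ell$ at all times after $\tau_*$.

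Since $\ell$ decays exponentially, (\ref{len}) shows that $\sup P$ does not tend to zero. Choose $\tau_j\to\infty$ and $x_j$ with $P(x_j,\tau_j)\ge c$. By (\ref{pt}), $\iota(x_j)\le C\ell$. The set $\{\iota\le C\ell\}$ has bounded diameter for each $C$, so $x_j$ stays at bounded distance from $x_0$.

Let $\widetilde m$ lie over $x_0$ and put $s_j=e^{\tau_j}$. The base is negatively curved and $f\to0$. So a subsequence of $(\widetilde M,\widetilde m,\widetilde g_{s_j}(1))$ converges smoothly to a warped product $h_\infty+\varphi^2dz^2$ on $\R^2\times\R$. The function $\varphi=\lim e^u$ is nonconstant, lies between positive constants, and has bounded derivatives.

The Ricci tensor of this limit has the vertical eigenvalue $-\Delta\varphi/\varphi$. Its horizontal part is $\frac12R\,h_\infty-\nabla^2\varphi/\varphi$. Suppose that the limit is locally homogeneous. Then the Ricci eigenvalues are constant. So $\Delta\varphi/\varphi$ is constant, as is the norm of the trace-free part of $\nabla^2\varphi/\varphi$. Along a maximizing sequence for $\varphi$ the Hessian becomes nonpositive, and along a minimizing sequence it becomes nonnegative. Hence $\Delta\varphi=0$. Then the Hessian tends to zero along these sequences, so $\nabla^2\varphi=0$ everywhere. As $\varphi$ is bounded, it is constant. This contradiction proves part 3. \qed

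\end{document}
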